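\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb CP}
\newcommand{\RP}{\mathbb RP}
\newcommand{\U}{\mathrm U}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\dd}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Algebraic minimal surfaces and harmonic maps of finite uniton number}
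\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{harmonic map, minimal surface, uniton, algebraic minimal cone, monodromy}
\subjclass[2020]{53C43, 53A10, 58E20}

\begin{abstract}
Harmonic maps of finite uniton number are given by algebraic formulae. We prove a converse: a real algebraic minimal surface in a sphere or complex projective space of any dimension either has finite uniton number or is part of an immersed minimal torus. In particular, no compact immersed minimal surface of genus at least two in $S^3$ is algebraic. For harmonic maps into any compact Lie group, we show that algebraicity forces the associated flat connections to have abelian monodromy on a finite cover.
\end{abstract}

\maketitle

\section{Introduction}

A map between Riemannian manifolds is \emph{harmonic} if it is a critical point of the energy. The non-constant weakly conformal harmonic maps from a Riemann surface are its branched \emph{minimal immersions}. When the target is a compact Lie group or symmetric space, a harmonic map from a surface determines a family of flat connections. On a compact surface, these all have trivial monodromy precisely when the map is of \emph{finite uniton number} \cite{uhlenbeck,segal}.

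Such maps are algebraic. F.E.~Burstall and M.A.~Guest \cite{burstall-guest} described them in terms of meromorphic functions, see also \cite[\S 2]{guest}. M.J.~Ferreira, B.A.~Sim\~oes and J.C.~Wood found explicit formulae for $\U(n)$ \cite{fsw-unitary} and $\mathrm O(n)$ \cite{fsw}, rational in freely chosen meromorphic functions, their derivatives and the conjugates of these. It is natural to ask which other harmonic maps can be described algebraically. For a minimal surface, the weakest form of the question asks only that its \emph{image} lie in a real algebraic set of dimension two; we then call the surface \emph{algebraic}.

We show (Theorem \ref{th:main}) that the flat connections of an algebraic harmonic map have abelian monodromy on a finite unramified cover. This leads to the following results.

(i) \emph{Spheres and complex projective spaces.} In any dimension, a compact immersed minimal surface of genus at least two is algebraic \emph{if and only if} it has finite uniton number (Corollary \ref{cor:iff}). So the algebraic ones are exactly the isotropic surfaces of E.~Calabi \cite{calabi} and J.~Eells and J.C.~Wood \cite{eells-wood}. With no assumption of compactness, and whatever the singularities of the algebraic set, an algebraic minimal surface is part of a compact isotropic surface or of an immersed minimal torus (Theorem \ref{th:local}).

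(ii) \emph{The $3$-sphere.} No non-zero homogeneous polynomial vanishes on a compact immersed minimal surface of genus at least two in $S^3$. The only compact embedded algebraic minimal surfaces are the great sphere and the Clifford torus (Theorem \ref{th:S3}). There are similar statements for special Lagrangian cones in $\C^3$ and surfaces of constant mean curvature in $\R^3$ (\S \ref{subsec:other}).

The study of algebraic minimal submanifolds of spheres, or equivalently of algebraic minimal cones, goes back to W.-Y.~Hsiang \cite{hsiang}, who raised the question of which closed minimal hypersurfaces are algebraic; see \cite{ntv} for later work. H.B.~Lawson \cite{lawson} found algebraic minimal tori of arbitrarily high degree in $S^3$, as well as embedded minimal surfaces of every genus. O.~Perdomo \cite{perdomo} determined the immersed examples of degree three. We know of no earlier result that bounds the genus without a bound on the degree, or that decides whether Lawson's embedded surfaces of higher genus are algebraic.

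Our method is to extend the flat connections to the complexification of the surface, which carries two foliations by null curves. Along the leaves of one foliation the holonomy is an entire function of the spectral parameter $\la$, and along those of the other it is an entire function of $\la^{-1}$. A loop which can be moved into a leaf of each foliation therefore has holonomy of constant trace. We produce enough such loops by extending C.~Simpson's Lefschetz theorem for the leaves of a holomorphic $1$-form \cite{simpson} to closed forms with arbitrary poles (Theorem \ref{th:leaves}); for generic logarithmic forms, compare \cite{rodriguez}. Related restrictions on local systems of rank two are in \cite{corlette-simpson,lpt}.

The passage from abelian monodromy to tori uses N.J.~Hitchin's construction of spectral data \cite{hitchin}, the polynomial Killing fields of \cite{bfpp} and the primitive lifts of Burstall \cite{burstall}. For immersed minimal surfaces in $S^3$, this step is due to S.~Heller \cite{heller}.

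Note that we do not decide which minimal tori are algebraic. For general symmetric spaces we obtain the statement on monodromy, but no bound on the genus.

\section{Preliminaries}

\subsection{Harmonic maps and flat families} \label{subsec:families}
Throughout, $M$ is a \emph{compact} connected Riemann surface, $z$ is a local complex coordinate, and ${}^*$ denotes conjugate transpose. By a \emph{flat family} on $M$ we mean a family of flat connections on $M\times\C^n$ of the form
\begin{equation} \label{family}
\nabla^\la=\dd+(\la^{-1}-1)\theta+(1-\la)\theta^* \qquad (\la\in\C\setminus\{0\}),
\end{equation}
where $\theta=\theta_z\,\dd z$ is a matrix of real analytic $(1,0)$-forms. The coefficient of $\la^{-1}$ in the curvature gives
\begin{equation} \label{holo}
\pa_{\bar z}\theta_z+[\theta_z^*,\theta_z]=0.
\end{equation}
The monodromy representation $\rho_\la$ of $\pi_1(M)$ depends holomorphically on $\la$. It is unitary for $|\la|=1$ and trivial for $\la=1$. We say that the family has \emph{abelian monodromy} if every $\rho_\la$ has abelian image; by analyticity, it suffices to check this for $|\la|=1$.

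A harmonic map $\varphi:M\to\U(n)$ is real analytic, and $\theta=-\tfrac12\varphi^{-1}\pa\varphi$ defines a flat family, its \emph{associated family}. The map has finite uniton number if and only if every $\rho_\la$ is trivial \cite{uhlenbeck,segal}. As usual, other compact Lie groups are treated as subgroups of $\U(n)$, and their symmetric spaces by means of the Cartan immersion.

\subsection{Maps into complex projective spaces and spheres} \label{subsec:CP}
We identify a point of $\CP^{n-1}$ with the orthogonal projection onto it, and a map into $\CP^{n-1}$ with a line subbundle of $M\times\C^n$. Maps into $S^{n-1}$ are included by composing with the totally geodesic immersion $S^{n-1}\to\RP^{n-1}\subset\CP^{n-1}$.

We recall the following facts from \cite{eells-wood,burstall-wood}. A harmonic map $\varphi:M\to\CP^{n-1}$ has a \emph{harmonic sequence} of real analytic subbundles $L_j$ \ $(j\in\Z)$ of rank at most one, with $L_0=\varphi$. If $L_j\neq0$, then $L_{j+1}$ and $L_{j-1}$ are generically the images of the second fundamental forms given by $\pa_z$ and $\pa_{\bar z}$ on $L_j$. The map is \emph{isotropic} if the $L_j$ are mutually orthogonal. This holds if and only if it belongs to the harmonic sequence of a holomorphic curve, and then it has finite uniton number. Otherwise no $L_j$ is zero, and there is an integer $r\geq1$, the \emph{isotropy order}, such that any $r+1$ consecutive $L_j$ are mutually orthogonal but $L_{r+1}$ is not orthogonal to $L_0$.

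In the non-isotropic case, following \cite{burstall}, set $\psi_j=L_j$ for $0\leq j<r$ and $\psi_r=(L_0\oplus\dots\oplus L_{r-1})^\perp$. Let $\pi_j$ be the orthogonal projection onto $\psi_j$, with indices taken modulo $r+1$, and put
\begin{equation} \label{primitive}
\theta=\sum_{j=0}^r\pi_{j+1}(\pa\pi_j)\pi_j\,.
\end{equation}

\begin{lemma}[cf.\ \cite{burstall}] \label{lem:primitive}
The form \eqref{primitive} defines a flat family, and $\dd\pi_0=[\theta-\theta^*,\pi_0]$. On $\psi_0$, $\theta^{r+1}$ is multiplication by a differential $q\not\equiv0$ of degree $r+1$, and $\theta(\theta^{r+1}-q)=0$.
\end{lemma}

\begin{proof}
The operator $\pa_z$ takes sections of $\psi_j$ to sections of $\psi_j\oplus\psi_{j+1}$. This is clear for $j<r$. For $j=r$ it follows by taking adjoints, since $\pa_{\bar z}$ takes $L_i$ into $L_i\oplus L_{i-1}$. Thus $\dd=D+\theta-\theta^*$, where $D$ is a connection preserving each $\psi_j$. This gives the formula for $\dd\pi_0$, and \eqref{family} becomes $D+\la^{-1}\theta-\la\theta^*$.

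If $r=1$, this is the associated family of the harmonic map $\pi_0-\pi_1$. If $r\geq2$, the coefficients of $\la^{-1}$, $1$ and $\la$ in its curvature shift the index $j$ by three different amounts. Their sum is the curvature of $\dd$, so each vanishes.

Finally, $\theta$ maps $L_0\to L_1\to\dots\to L_r\to L_0$. Each arrow is generically non-zero, the last because $L_{r+1}$ is not orthogonal to $L_0$. So $q\not\equiv0$, and $\theta^{r+1}=q$ on $L_0\oplus\dots\oplus L_r$, which contains the image of $\theta$.
\end{proof}

\subsection{Algebraic harmonic maps} \label{subsec:algebraic}
Identify $M$ with the diagonal of $M\times\overline M$, and let $\mathcal M$ be the field of germs along $M$ of meromorphic functions on $M\times\overline M$. It contains the complex-valued real analytic functions on $M$, and complex conjugation extends to it.

Let $x,y:M\to\R$ be real analytic with $\dd x\wedge\dd y\not\equiv0$, and let $\A\subset\mathcal M$ be the field of elements algebraic over $\C(x,y)$. It is preserved by conjugation and by the derivations $\pa_x,\pa_y$ dual to $\dd x,\dd y$. We call the pair $(x,y)$ \emph{admissible} if $s=y_z/x_z$ lies in $\A$. In that case,
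$$
\pa_1=\pa_x+s\,\pa_y=x_z^{-1}\pa_z \quad\text{and}\quad \pa_2=\pa_x+\bar s\,\pa_y=x_{\bar z}^{-1}\pa_{\bar z}
$$
preserve $\A$. We write $\omega_1,\omega_2$ for the dual $1$-forms, which are of type $(1,0)$ and $(0,1)$.

\begin{definition}
A real analytic map from $M$ to a space of vectors or matrices is \emph{algebraic} if its entries lie in $\A$ for some admissible pair. A flat family is \emph{algebraic} if the entries of $\theta(\pa_1)$ lie in $\A$ for some admissible pair.
\end{definition}

\begin{lemma} \label{lem:algebraic}
\begin{enumerate}
\item[(i)] A non-constant weakly conformal real analytic map $\varphi$ from $M$ to a Euclidean space is algebraic if and only if its image lies in a real algebraic set of dimension two.
\item[(ii)] Harmonic maps of finite uniton number are algebraic.
\item[(iii)] If a harmonic map is algebraic, so are the flat families attached to it in \S\S \ref{subsec:families} and \ref{subsec:CP}.
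\end{enumerate}
\end{lemma}

\begin{proof}
(i) The dimension of the Zariski closure of the image is the transcendence degree of the field generated by the real components of $\varphi$. This is two if $\varphi$ is algebraic. Conversely, suppose that it is two, and take for $x,y$ two components with $\dd x\wedge\dd y\not\equiv0$. Then all components lie in $\A$. By conformality, $s$ satisfies $|\pa_x\varphi|^2+2s\langle\pa_x\varphi,\pa_y\varphi\rangle+s^2|\pa_y\varphi|^2=0$, so $s\in\A$.

(ii) The entries of such a map are algebraic functions of meromorphic functions on $M$ and their conjugates \cite{burstall-guest}, \cite[\S 2]{guest}, \cite{fsw-unitary}. Take $x+\mathrm iy=w/(1+|w|^2)$ for any non-constant meromorphic function $w$.

(iii) This is clear for the associated family. If $\pi$ is the projection onto $L_j$, then the projection onto $L_{j+1}$ is $BB^*/\tr(BB^*)$, where $B=(1-\pi)(\pa_1\pi)\pi$. So all the $\pi_j$ in \eqref{primitive} have entries in $\A$.
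\end{proof}

\section{The monodromy of an algebraic harmonic map}

\subsection{Complexification} \label{subsec:model}
Fix an algebraic flat family. Put $\Theta_1=\theta(\pa_1)$ and $\Theta_2=\Theta_1^*$, and let $\K\subset\A$ be the field generated over $\C$ by $x,y,s,\bar s$ and the entries of $\Theta_1,\Theta_2$. It is a finite extension of $\C(x,y)$, so it is preserved by $\pa_1$ and $\pa_2$. It is also preserved by conjugation.

Hence $\K$ is the function field of a smooth connected affine complex surface $U_0$ defined over $\R$. We denote the conjugation of $U_0$ by $\tau$, and we shall freely replace $U_0$ by smaller $\tau$-invariant Zariski open subsets. So we may assume that $\Theta_1,\Theta_2$ are regular and that $\omega_1,\omega_2$ are regular and everywhere independent. Then
\begin{equation} \label{cx-family}
\nabla^\la=\dd+\alpha_\la\,,\qquad \alpha_\la=(\la^{-1}-1)\Theta_1\omega_1+(1-\la)\Theta_2\omega_2\,,
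\end{equation}
is a family of flat holomorphic connections on $U_0\times\C^n$. The involution $\tau$ exchanges the foliations $\omega_1=0$ and $\omega_2=0$, and
\begin{equation} \label{reality}
\tau^*\alpha_\la=-\alpha_\la^* \qquad (|\la|=1).
\end{equation}

The inclusion $\K\subset\mathcal M$ gives a holomorphic map $W\setminus H\to U_0$, where $W$ is a tubular neighbourhood of $M$ in $M\times\overline M$ and $H$ is a proper analytic subset. This map sends $M\setminus H$ to fixed points of $\tau$, and it pulls \eqref{cx-family} back to the holomorphic extension of \eqref{family}. We thus have homomorphisms
\begin{equation} \label{groups}
\pi_1(M)=\pi_1(W)\longleftarrow\pi_1(W\setminus H)\longrightarrow\pi_1(U_0)
\end{equation}
compatible with the monodromy representations, all of which we denote by $\rho_\la$. The left-hand arrow is surjective, as $H$ has real codimension at least two.

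\subsection{Finding a closed $1$-form}
The next lemma adapts a standard way of finding the leading term at an irregular singularity, cf.\ \cite[\S 11]{katz}. The case $m=0$ of its proof is related to the criterion for finite uniton number in \cite{apw}.

\begin{lemma} \label{lem:closed}
Suppose that the monodromy on $M$ is not trivial for all $\la$. Then there are a non-zero $h\in\K$ and an integer $l\geq1$ such that $h^{1/l}\omega_1$ is closed.
\end{lemma}

\begin{proof}
Consider the operators $\nabla_1=\pa_1+(\la^{-1}-1)\Theta_1$ and $\nabla_2=\pa_2+(1-\la)\Theta_2$ on $\K(\la)^n$. Write $[\pa_2,\pa_1]=a\pa_1+b\pa_2$ with $a,b\in\K$. By flatness, $[\nabla_2,\nabla_1]=a\nabla_1+b\nabla_2$.

By the cyclic vector lemma \cite{katz-cyclic}, there is a vector $v$ such that $v,\nabla_1v,\dots,\nabla_1^{n-1}v$ is a basis. Write $\nabla_1^nv=\sum_{j=1}^nc_j\nabla_1^{n-j}v$. Let $m/k$ be the least non-negative rational number such that no $\la^{jm/k}c_j$ has a pole at $\la=0$; we take $k=1$ if $m=0$. Adjoin $t$ with $t^k=\la$, let $\OO$ be the local ring of $\K[t]$ at $t=0$, and put $T=t^m\nabla_1$. The lattice $\Lambda'=\sum_{j<n}\OO\,T^jv$ is preserved by $T$.

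Now put $\Lambda=\sum_{j\geq0}T^j\OO^n$. By the Leibniz rule this is an $\OO$-module. It lies in $t^{-e}\Lambda'$ for some $e$, so it is also a lattice preserved by $T$. Since $\nabla_2$ preserves $\OO^n$ and
\begin{equation} \label{bracket}
[\nabla_2,T]=aT+t^mb\nabla_2\,,
\end{equation}
induction on $j$ shows that $\nabla_2$ preserves $\Lambda$.

\emph{Suppose that $m=0$.} In a basis of $\Lambda$, the coefficients of $\nabla^\la$ lie in $\OO$. Shrink $U_0$ so that these coefficients, and the entries of the change of basis and of its inverse, have the form $\la^eP/Q$, where $P,Q$ are polynomials in $\la$ with coefficients regular on $U_0$ and $Q(0)=1$. Along any given loop in $U_0$ the change of basis is then valid for small $\la\neq0$, and the new connection form is bounded. By \eqref{groups}, $\tr\rho_\la(\gamma)$ is bounded near $\la=0$ for every $\gamma\in\pi_1(M)$. Unitarity on the unit circle gives $\tr\rho_{1/\bar\la}(\gamma)=\overline{\tr\rho_\la(\gamma^{-1})}$, so it is bounded near $\infty$ too. It is therefore constant, equal to its value $n$ at $\la=1$. A unitary matrix of trace $n$ is the identity, so the monodromy is trivial, contrary to hypothesis.

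\emph{Hence $m>0$.} Then $T$ induces $\K$-linear endomorphisms of $\Lambda'/t\Lambda'$ and $\Lambda/t\Lambda$. The first is a companion matrix which, by the choice of $m/k$, is not nilpotent. Nor is the second, which we call $T_0$: otherwise $T^n\Lambda\subset t\Lambda$, and a high power of $T$ would map $\Lambda'$ into $t\Lambda'$. So $h=\tr T_0^l$ is non-zero for some $l\geq1$.

By \eqref{bracket}, $[\nabla_2,T_0]=aT_0$, whence $\pa_2h=lah$. Thus $f=h^{1/l}$ satisfies $\pa_2f=af$, and $\dd(f\omega_1)(\pa_2,\pa_1)=\pa_2f-af=0$.
\end{proof}

\subsection{The leaves of a closed algebraic $1$-form}
A \emph{first integral} of a $1$-form $\eta$ will mean a non-constant rational function $F$ with $\dd F\wedge\eta=0$. We use the theorem of J.-P.~Jouanolou \cite{jouanolou} that a rational $1$-form on a projective surface with infinitely many algebraic integral curves has a first integral.

\begin{theorem} \label{th:leaves}
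Let $U$ be a smooth connected affine complex surface, and let $\eta$ be a closed regular $1$-form on $U$ with no zeros and no first integral. Then every loop $\gamma$ in $U$ with $\int_\gamma\eta=0$ is freely homotopic to a loop in a leaf of the foliation $\eta=0$.
\end{theorem}

\begin{proof}
Let $\zeta:\wt U\to\C$ be a primitive of $\eta$ on the universal cover. We show that $\zeta^{-1}(c)$ is connected for all $c$ outside a countable set. This suffices: the deck transformation given by $\gamma$ preserves each fibre of $\zeta$, and a path in a fibre from a point to its translate projects to the required loop.

\emph{Step 1: a compactification.} Write $U=X\setminus D$, with $X$ smooth and projective and $D$ a divisor with normal crossings. Call a point of $X$ \emph{ordinary} if, near it, there is a holomorphic vector field $\xi$ tangent to $D$ with $\eta(\xi)=1$. All points of $U$ are ordinary. We arrange that $\eta$ is holomorphic near every point which is not ordinary.

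Near a point of $D$, integration of Laurent series gives $\eta=\dd h+\ell$, where $h$ is meromorphic with poles in $D$ and $\ell$ is a closed form with logarithmic poles along $D$. Cover $D$ by finitely many relatively compact sets of this kind, and resolve the finitely many points of indeterminacy of the functions $h$ by blowing up points of $D$. Then, near every point of $D$, we have such an expression with $h$ or $1/h$ holomorphic.

Take coordinates $u_1,u_2$ at the point with $D\subset\{u_1u_2=0\}$. If $h$ has a pole, it is a unit times $u_1^{-p_1}u_2^{-p_2}$ with, say, $p_1>0$. Then $\eta(u_1\pa/\pa u_1)$ is a unit times $h$, and dividing $u_1\pa/\pa u_1$ by it shows that the point is ordinary. If $h$ is holomorphic, then $\eta$ is a closed logarithmic form, so its residues are constant. If the residue along $u_i=0$ is non-zero, $\eta(u_i\pa/\pa u_i)$ is a unit and the point is again ordinary. In the remaining case $\eta$ is holomorphic, as required.

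Let $Z\subset D$ be the closed set of points which are not ordinary. Near each of its points it is the zero set of $\eta$, considered as a section of $\Omega^1_X(\log D)$. So $Z$ is a finite union of points and of components of $D$ on which $\eta$ pulls back to zero. On a neighbourhood of $Z$ we can therefore write $\eta=\dd g$, with $g$ holomorphic and $g|_Z=0$. At the points of this neighbourhood outside $Z$, the fields $\xi$ show that $g$ is a submersion, that $D$ is smooth, and that $g|_D$ is a submersion.

\emph{Step 2: tubes around $Z$.} Let $Z_0$ be a connected component of $Z$. If $Z_0$ were open in $g^{-1}(0)$, the nearby level sets of $g$ would contain infinitely many compact curves, and $\eta$ would have a first integral. So there are points of $g^{-1}(0)\cap U$ arbitrarily near $Z_0$.

By Sard's theorem, we can choose a small compact neighbourhood $B$ of $Z_0$ whose boundary is smooth, is transverse to $g^{-1}(0)$, and misses $g^{-1}(0)\cap D$. For a small open disc $\Delta$ about $0$, let $E$ be the component of $\operatorname{int}B\cap g^{-1}(\Delta)$ containing $Z_0$; we call $E$ a \emph{tube}. The set $E'=(E\cap U)\setminus g^{-1}(0)$ is connected. By Ehresmann's theorem, applied relative to $\pa B$ and $D$, the map $g:E'\to\Delta\setminus\{0\}$ is a fibre bundle.

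We now argue as in \cite[Lemma 1.5]{nori}. There is a local section of $g$ through a point of $g^{-1}(0)\cap E\cap U$. A small circle in this section maps to a generator of $\pi_1(\Delta\setminus\{0\})$. Hence the fibres of $E'$ are connected, and $\pi_1(E')$ is generated by this circle and the fundamental group of a fibre. The circle is contractible in $E\cap U$, and $\pi_1(E')\to\pi_1(E\cap U)$ is surjective. We conclude:
\begin{itemize}
\item[($*$)] a path in $E\cap U$ whose ends lie in the same fibre of $E'$ is homotopic in $E\cap U$, with ends fixed, to a path in that fibre.
\end{itemize}

\emph{Step 3: two uniform properties.} Over the tubes, the function $\zeta-g$ on $\wt U$ is locally constant; let $C\subset\C$ be the countable set of its values. Fix a metric on $X$. Define the \emph{size} of a path in $\wt U$ to be the larger of the diameters of its images in $X$ and, under $\zeta$, in $\C$. We claim that there are $\delta,\varepsilon>0$ with the following properties.
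\begin{itemize}
\item[(a)] Suppose that $p,q\in\wt U$ are joined by a path of size less than $\delta$, and that $\zeta(p),\zeta(q)\notin C$. Then they are joined by a path lying over any given open disc containing $\zeta(p)$ and $\zeta(q)$. If $\zeta(p)=\zeta(q)$, they are joined by a path in a fibre of $\zeta$.
\item[(b)] If $p\in\wt U$, $a\notin C$ and $|a-\zeta(p)|<\varepsilon$, then $p$ is joined to a point of $\zeta^{-1}(a)$ by a path of size less than $\delta/3$.
\end{itemize}

Cover $X$ by the tubes and by finitely many open sets $V$, on each of which the flow $\phi^w$ of some field $\xi$ is defined for complex times $|w|<\delta_0$. These flows preserve $U$. They lift to $\wt U$, where they add $w$ to $\zeta$. Let $\delta<\delta_0$ be a Lebesgue number of the cover, and let $\sigma:[0,1]\to\wt U$ be a path as in (a).

If $\sigma$ lies over some $V$, replace $\sigma(t)$ by $\phi^{w(t)}(\sigma(t))$, where $w(t)=(1-t)\zeta(p)+t\zeta(q)-\zeta(\sigma(t))$. The new path joins $p$ to $q$ over a line segment. If $\sigma$ lies over a tube $E$, then $\zeta-g$ has a constant value $c_0\in C$ along it, so $p$ and $q$ lie over $E'$. The given disc meets $c_0+(\Delta\setminus\{0\})$ in a connected set. Join $\zeta(p)$ to $\zeta(q)$ in that set, by a constant path if they are equal, and lift this path starting at $p$, using the fibre bundle $E'$. By ($*$), its end is joined to $q$ in a fibre of $\zeta$. This proves (a).

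By compactness of $X$, it suffices to prove (b) for $p$ over a neighbourhood of each point of $X$. Near an ordinary point, use the flow. About a point of $Z$, take a ball $B'$ in a tube such that $B'$ and $g(B')$ have diameter less than $\delta/3$. Choose $\varepsilon$ so that $g(B')$ contains the disc of radius $2\varepsilon$ about $0$. If $p$ lies over $B'\cap\{|g|<\varepsilon\}$, then $g(p)+a-\zeta(p)$ is a non-zero point of that disc. The corresponding level curve of $g$ in $B'$ is not contained in $D$. So we can reach it by a path in the connected set $B'\cap U$, and the lift of this path proves (b).

\emph{Step 4: conclusion.} Let $c\notin C$ and $p,q\in\zeta^{-1}(c)$. They are joined by a path lying over the open disc of some radius $R$ about $c$. Divide this path into arcs of size less than $\delta/3$. If $R>\varepsilon$, use (b) to move each interior point of division to a point where $\zeta\notin C$ and $|\zeta-c|<R-\varepsilon/2$. Consecutive new points are joined by paths of size less than $\delta$. So, by (a), $p$ and $q$ are joined over the disc of radius $R-\varepsilon/2$.

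After finitely many repetitions, $R\leq\varepsilon$. We can then move all the points of division into $\zeta^{-1}(c)$, and (a) joins $p$ to $q$ in $\zeta^{-1}(c)$.
\end{proof}

\subsection{The main theorem}

\begin{theorem} \label{th:main}
An algebraic flat family on a compact Riemann surface has abelian monodromy on some finite unramified cover. In particular, this holds for the associated family of any algebraic harmonic map into a compact Lie group.
\end{theorem}

\begin{proof}
We may assume that the monodromy is not trivial. Let $h$ and $l$ be as in Lemma \ref{lem:closed}, and shrink $U_0$ so that $h$ and its conjugate $\bar h\in\K$ are regular and nowhere zero. The set
$$
\{(u,f_1,f_2)\in U_0\times\C^2: f_1^l=h(u),\ f_2^l=\bar h(u)\}
$$
is a finite unramified cover of $U_0$, to which $\tau$ lifts by $(u,f_1,f_2)\mapsto(\tau u,\bar f_2,\bar f_1)$. This lift has a fixed point over each fixed point in $U_0$. Let $U$ be the component containing one of them, and let $\Pi$ be its fundamental group, based at that point. The form $\eta=f_1\omega_1$ on $U$ is closed, regular and nowhere zero. By \eqref{groups}, it suffices to find a subgroup of finite index in $\Pi$ on which $\rho_\la$ is abelian for all $|\la|=1$.

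We first find a normal subgroup $N_1$ of $\Pi$ whose elements are freely homotopic to loops in leaves of $\omega_1=0$. The elements of $N_2=\tau_*N_1$ are then freely homotopic to loops in leaves of $\omega_2=0$.

\emph{Case 1: $\eta$ has no first integral.} By Theorem \ref{th:leaves}, we may take $N_1=N_2=[\Pi,\Pi]$.

\emph{Case 2: $\eta$ has a first integral.} By Stein factorization and generic topological triviality, there are a Zariski open set $U_1\subset U$ and a morphism $F:U_1\to\Sigma$ onto a smooth curve which is a topological fibre bundle with connected fibres lying in leaves of $\omega_1=0$. Let $N_1$ be the image of $\ker\bigl(\pi_1(U_1)\to\pi_1(\Sigma)\bigr)$ under the surjection $\pi_1(U_1)\to\Pi$. The conjugate of a general fibre meets $U_1$ in an algebraic curve on which $F$ is not constant, since $\omega_1\wedge\omega_2\neq0$. The fundamental group of that curve has image of finite index in $\pi_1(\Sigma)$, and its image in $\Pi$ lies in $N_2$. Hence $N_1N_2$ has finite index in $\Pi$.

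In both cases, \eqref{cx-family} shows that $\tr\rho_\la(\gamma)$ is an entire function of $\la$ for $\gamma\in N_1$, and an entire function of $\la^{-1}$ for $\gamma\in N_2$. For $\gamma\in N_1\cap N_2$ it is therefore constant, equal to its value $n$ at $\la=1$.

Now fix $\la$ with $|\la|=1$. By \eqref{reality},
\begin{equation} \label{adjoint}
\rho_\la(\tau_*\gamma)=(\rho_\la(\gamma)^*)^{-1}\qquad(\gamma\in\Pi).
\end{equation}
So $\rho_\la(\Pi)$ is closed under adjoints, and $\rho_\la$ is completely reducible. By Clifford's theorem, so is its restriction to the normal subgroup $N_1\cap N_2$. That restriction has the character of a trivial representation, so it is trivial. In Case 1, this says that $\rho_\la(\Pi)$ is abelian.

In Case 2, let $\Gamma,\Gamma_1,\Gamma_2$ be the Zariski closures of the images of $\Pi,N_1,N_2$. Since $[N_1,N_2]\subset N_1\cap N_2$, the groups $\Gamma_1$ and $\Gamma_2$ commute with each other. The group $\Gamma$ is closed under adjoints, so it is reductive with maximal compact subgroup $\Gamma\cap\U(n)$. Its normal subgroup $\Gamma_1$ is also reductive, and so is the Zariski closure of a compact subgroup. Conjugating in $\Gamma$, we may take that compact subgroup to lie in $\U(n)$. Thus $\Gamma_1$ is closed under adjoints, and \eqref{adjoint} gives $\Gamma_2=\Gamma_1$. Hence $\Gamma_1$ is abelian and contains $\rho_\la(N_1N_2)$, which completes the proof.
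\end{proof}

\section{Classifications}

\subsection{Flat families with abelian monodromy}
A \emph{polynomial Killing field} of a flat family is a matrix-valued function $\xi(\la)=\xi_0+\la\xi_1+\dots+\la^d\xi_d$ on $M$ which is a parallel endomorphism for every $\nabla^\la$. Its coefficients are real analytic, and the lowest-order terms of the equation $\nabla^\la\xi=0$ give
\begin{equation} \label{leading}
[\theta,\xi_0]=0,\qquad \pa_{\bar z}\xi_0+[\theta_z^*,\xi_0]=0.
\end{equation}

\begin{proposition} \label{prop:abelian}
Suppose that a flat family on $M$ has abelian monodromy. Then the semisimple part of $\theta$ is a finite sum $\sum_J\beta_JQ_J$, where the $\beta_J$ are holomorphic $1$-forms on $M$ and the $Q_J$ are complementary idempotents, each of which is the constant term of a polynomial Killing field.
\end{proposition}

\begin{proof}
For $\la\neq0$, the parallel endomorphisms form the kernel of the operator
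$$
\mathcal D_\la\xi=\bigl(\la\,\pa\xi+(1-\la)[\theta,\xi],\ \bar\pa\xi+(1-\la)[\theta^*,\xi]\bigr).
$$
These operators form a pencil $\mathcal D_0+\la\mathcal D_\infty$, every member of which, including $\mathcal D_0$ and $\mathcal D_\infty$, has injective symbol. So, as a map of Sobolev spaces $H^3\to H^2$, each member has finite-dimensional kernel and closed range.

As in \cite{hitchin}, the generic kernels extend to a holomorphic subbundle $\V$ of $\CP^1\times H^3$. Indeed, near $\la_0\in\CP^1$, the composite of $\mathcal D_\la$ with the projection onto the range of $\mathcal D_{\la_0}$ is surjective and Fredholm, so its kernels form a holomorphic bundle of finite rank. The restriction of $\mathcal D_\la$ to this bundle has constant rank away from isolated points, and its kernel extends across those points.

Thus $\V_\la=\ker\mathcal D_\la$ for all but finitely many $\la$. Any element of a fibre $\V_\la$ with $\la\in\C$ is a value of a meromorphic section of $\V$ with a pole only at $\infty$. Such a section is a polynomial Killing field.

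For general $\la$ on the unit circle, $\V_\la$ is the commutant of an abelian group of unitary matrices, so it contains an element with distinct eigenvalues. Extend this to a polynomial Killing field $\xi$. Its characteristic polynomial is constant on $M$. After a substitution $\la=t^k$, the roots are distinct holomorphic functions $\mu_1,\dots,\mu_n$ of $t$ near $0$. For small $t\neq0$, the matrices
$$
P_j(t)=\prod_{i\neq j}\frac{\xi-\mu_i}{\mu_j-\mu_i}
$$
are complementary parallel idempotents of rank one. They are meromorphic in $t$, with values in a finite-dimensional space of real analytic functions on $M$. For $J\subset\{1,\dots,n\}$, put $P_J=\sum_{j\in J}P_j$.

Let $v_j$ be a non-zero column of $P_j$, multiplied by a power of $t$ so as to be holomorphic in $t$ with $v_j(0)\not\equiv0$ on $M$. Normalize each $v_J=\bigwedge_{j\in J}v_j$ in the same way, and choose a coordinate disc $B\subset M$ on which no $v_J(0)$ vanishes. Since $P_j$ is parallel, on $B$ we have
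$$
\bigl(\la\,\pa_z+(1-\la)\theta_z\bigr)v_j=a_jv_j
$$
with $a_j$ holomorphic in $t$ at $0$. Letting $\theta_z$ act on exterior powers as a derivation and setting $t=0$, we obtain $\theta_zv_J(0)=\sum_{j\in J}a_j(0)\,v_J(0)$.

The decomposable multivector $v_J(0)$ represents the limit $W_J$ of the image of $P_J(t)$ as $t\to0$. So $W_J$ is preserved by $\theta_z$, with trace $\sum_{j\in J}a_j(0)$. Since $W_{J'}\subset W_J$ for $J'\subset J$, the eigenvalues of $\theta_z$ on $W_J$ are the $a_j(0)$ with $j\in J$.

Now partition $\{1,\dots,n\}$ according to the real analytic functions $a_j(0)$, let $J$ run over the parts, and shrink $B$ so that different functions are nowhere equal. Then the $W_J$ are the generalized eigenspaces of $\theta_z$, so they are complementary. Hence each $P_J(t)$ converges on $B$ as $t\to0$. Its polar coefficients vanish on $B$, and so, by analyticity, on $M$.

Put $Q_J=P_J(0)\in\V_0$ and $\beta_J=\tr(\theta Q_J)/|J|$. By \eqref{holo} and \eqref{leading}, $\beta_J$ is holomorphic and $Q_J$ commutes with $\theta$. Finally, $\theta-\sum\beta_JQ_J$ is nilpotent on $B$, and so everywhere.
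\end{proof}

\subsection{Spheres and complex projective spaces}

\begin{theorem} \label{th:CP}
Let $\varphi$ be an algebraic harmonic map from a compact Riemann surface $M$ to $\CP^{n-1}$ or $S^{n-1}$, and suppose that it is not isotropic.
\begin{enumerate}
\item[(i)] If $\dd\varphi$ is nowhere zero, then $M$ has genus one.
\item[(ii)] If $\varphi$ is weakly conformal, then its pull-back to some finite unramified cover $M'$ of $M$ is the composite of a holomorphic map from $M'$ onto a torus and a conformal minimal immersion of that torus.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to treat $\CP^{n-1}$, since an immersed torus in $\RP^{n-1}$ has a cover of degree at most two which lifts to $S^{n-1}$. The flat family of Lemma \ref{lem:primitive} is algebraic by Lemma \ref{lem:algebraic}. By Theorem \ref{th:main}, it has abelian monodromy on a finite unramified cover $M'$, where we apply Proposition \ref{prop:abelian}.

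Since $\theta(\theta^{r+1}-q)=0$ with $q\not\equiv0$, the form $\theta$ is generically semisimple. So $\theta=\sum\beta_JQ_J$, and each $\beta_J$ is zero or an $(r+1)$st root of $q$. The $\beta_J$ are therefore constant multiples of a single holomorphic $1$-form $\beta$ with $\beta^{r+1}=q$. Thus
\begin{equation} \label{factor}
\theta=\xi_0\,\beta
\end{equation}
for some polynomial Killing field $\xi=\xi_0+\dots+\la^d\xi_d$ on $M'$.

By continuity, at every point $\xi_0$ maps $\psi_0$ into $\psi_1$ and $\xi_0^{r+1}$ is the identity on $\psi_0$. So $[\xi_0,\pi_0]$ is nowhere zero. As $\pa\pi_0=[\xi_0,\pi_0]\beta$, the zeros of $\dd\varphi$ on $M'$ are exactly the zeros of $\beta$. If there are none, then $M'$, and so $M$, has genus one. This proves (i).

For (ii), substitute \eqref{factor} into $\nabla^\la\xi=0$ and $\dd\pi_0=[\theta-\theta^*,\pi_0]$. We find that $Y=(\pi_0,\xi_0,\dots,\xi_d)$ satisfies an autonomous system
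$$
\dd Y=F(Y)\,\beta+G(Y)\,\bar\beta,
$$
where $F$ and $G$ are real polynomial maps. Near any $p\in M'$, choose a coordinate $u$ centred at $p$ with $\zeta:=\int_p\beta=u^k$. By uniqueness for ordinary differential equations along the rays from $u=0$, the value of $Y$ is obtained from $Y(p)$ by flowing for unit time along the vector field $\zeta F+\bar\zeta G$. So $Y$ is a real analytic function of $\zeta$ near $p$.

It follows that the flows of the fields $\zeta F+\bar\zeta G$ \ $(\zeta\in\C)$ preserve the compact set $Y(M')$ and commute on it. They define an action of $\C$ on $Y(M')$, which is transitive because each orbit has open preimage in $M'$. Along the orbit, $\pi_0$ is a conformal harmonic function of $\zeta$ with nowhere zero derivative, and so it is a conformal minimal immersion. In particular, the stabilizer $\Lambda\subset\C$ is discrete. The induced map $M'\to\C/\Lambda$ is locally $\int\beta$, so it is holomorphic and non-constant. As $M'$ is compact, $\C/\Lambda$ is a torus.
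\end{proof}

Combining this with Lemma \ref{lem:algebraic}, we obtain

\begin{corollary} \label{cor:iff}
Let $\varphi$ be a conformal minimal immersion of a compact Riemann surface of genus different from one into a sphere or complex projective space. The following are equivalent:
\begin{enumerate}
\item[(i)] the image of $\varphi$ lies in a real algebraic set of dimension two;
\item[(ii)] $\varphi$ is isotropic;
\item[(iii)] $\varphi$ has finite uniton number. \qed
\end{enumerate}
\end{corollary}

\subsection{Removing the compactness assumption}
A piece of an algebraic minimal surface always extends to a compact branched one.

\begin{lemma} \label{lem:closing}
Let $N$ be a sphere or complex projective space, and let $S$ be a connected immersed minimal surface in $N$ which lies in a real algebraic set of dimension two. Then $S$ lies in the image of a non-constant algebraic weakly conformal harmonic map from a compact Riemann surface to $N$.
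\end{lemma}

\begin{proof}
As $S$ is real analytic, its Zariski closure is irreducible. Take a projective resolution of singularities of it, defined over $\R$. Since $N$ is bounded, the real points of the resolution form a compact surface $R$ with an analytic map $\nu:R\to N$. The mean curvature vector is a rational function which vanishes on $S$, so $\nu$ is minimal wherever it is an immersion. The set $\Delta\subset R$ where it is not an immersion is a finite union of points and analytic arcs.

\emph{We claim that $\nu$ is constant on each of these arcs.} Otherwise, near a general point of such an arc, there are analytic coordinates on $R$ and $N$ in which the arc is $t=0$ and
$$
\nu(s,t)=\bigl(s,\ t^k,\ t^{k+1}h(s,t)\bigr)
$$
with $k\geq2$ and $h$ analytic and vector-valued. The image of the half $t\geq0$ is the graph of a function of $(s,t^k)$ which is $C^{1,1/k}$ up to the boundary, vanishes there, and solves the minimal surface system. That system is elliptic with scalar principal part. By the Schauder estimates and Morrey's theorem on analyticity at the boundary \cite{morrey}, the function is analytic up to the boundary. So $\nu$ is a power series in $s$ and $t^k$, and its complexification is $k$-to-one near the point. This is impossible for a birational map, which proves the claim.

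Let $M_0$ be a component of the orientation cover of $R\setminus\Delta$ whose image contains an open piece of $S$, and give it the induced conformal structure. It has finite topological type because $R\setminus\Delta$ is semialgebraic. The map $\nu$ is conformal and harmonic on $M_0$, with finite energy. By the claim, it tends to a point along each end.

Each end is conformally a punctured disc or an annulus of finite modulus. In the second case, $\nu$ extends with a constant value to the boundary circle, and is smooth up to it \cite{qing}. By conformality, $\pa\nu$ then vanishes on the circle. Being a holomorphic section, it vanishes identically, a contradiction. So all the ends are punctures. By removal of singularities \cite{sacks-uhlenbeck}, $\nu$ extends to a harmonic map of a compact Riemann surface, which is algebraic by Lemma \ref{lem:algebraic}(i). Its image contains an open piece of $S$, and so, by analytic continuation away from the finitely many branch values, all of $S$.
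\end{proof}

Together with Theorem \ref{th:CP}(ii), this gives

\begin{theorem} \label{th:local}
A connected algebraic minimal surface in a sphere or complex projective space is contained in a compact isotropic branched minimal surface or in an immersed minimal torus. \qed
\end{theorem}

\begin{example}
Both possibilities occur. By a theorem of R.~Bryant \cite{bryant}, every compact Riemann surface has an isotropic conformal minimal immersion into $S^4$. The minimal tori $(\mathrm e^{\mathrm imx}\cos y,\ \mathrm e^{\mathrm ikx}\sin y)$ in $S^3\subset\C^2$ of Lawson \cite{lawson} satisfy $\operatorname{Im}(z_1^k\bar z_2^m)=0$. On the other hand, a full isotropic surface in a sphere requires the dimension of the sphere to be even \cite{calabi}. So every full algebraic minimal surface in an odd-dimensional sphere is part of a torus.
\end{example}

\section{Minimal cones and surfaces of constant mean curvature}

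\subsection{Algebraic minimal cones in $\R^4$}

\begin{theorem} \label{th:S3}
Let $S$ be a connected immersed minimal surface in $S^3\subset\R^4$ on which some non-zero homogeneous polynomial vanishes. Then $S$ lies in a great sphere or in an immersed minimal torus. If $S$ is compact and orientable, its genus is at most one. If $S$ is compact and embedded, it is a great sphere or a Clifford torus.
\end{theorem}

\begin{proof}
The polynomial does not vanish identically on $S^3$, so $S$ is algebraic. An isotropic surface in $S^3$ has zero Hopf differential, and so is totally geodesic. The first two statements thus follow from Theorem \ref{th:local} and Corollary \ref{cor:iff}. A compact embedded surface in $S^3$ is orientable, so the last follows from the theorem of S.~Brendle \cite{brendle} that every embedded minimal torus in $S^3$ is congruent to the Clifford torus.
\end{proof}

In particular, none of Lawson's surfaces $\xi_{m,k}$ of genus $mk\geq2$ is algebraic. The only three-dimensional algebraic minimal cones in $\R^4$ which are smooth away from the origin are the hyperplanes and the cones congruent to $x_1^2+x_2^2=x_3^2+x_4^2$.

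\subsection{Special Lagrangian cones and surfaces in $\R^3$} \label{subsec:other}

\begin{corollary}
The link of a special Lagrangian cone in $\C^3$ is not algebraic if it is a compact oriented immersed surface of genus at least two.
\end{corollary}

\begin{proof}
The link projects to a minimal Lagrangian immersion into $\CP^2$, which is algebraic if the link is. By Corollary \ref{cor:iff} it would be isotropic, so that its cubic form vanishes. It would then be totally geodesic, and so would cover $\RP^2$, which is impossible.
\end{proof}

This applies to the cones of M.~Haskins and N.~Kapouleas \cite{haskins-kapouleas}. The next result applies to the compact surfaces of Kapouleas \cite{kapouleas}. For algebraic surfaces of constant mean curvature without singular points, see \cite{barbosa-docarmo}.

\begin{corollary}
A compact immersed surface of constant mean curvature in $\R^3$ on which some non-zero polynomial vanishes is a round sphere or has genus one.
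\end{corollary}

\begin{proof}
By Lemma \ref{lem:algebraic}(i) the immersion is algebraic, and hence so is its Gauss map $M\to S^2=\CP^1$. The Gauss map is harmonic, and its differential is nowhere zero because the mean curvature is non-zero. If it is isotropic, it is holomorphic or antiholomorphic, and the surface is totally umbilic. Otherwise Theorem \ref{th:CP}(i) applies.
\end{proof}

\end{document}
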